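\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\gam}[1]{\gamma_{\mathrm{#1}}}

\title{Square-root cancellation and asymptotic spectral gap\\ for nonlinear open partially expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The asymptotic spectral gap of a generic open partially expanding map is conjectured to be $\frac12\Pr(2(V-J))$. We prove the upper bound in this conjecture for \textbf{every} smooth system satisfying an explicit nonlinearity condition, when $V-(1-\frac\delta2)J$ is constant; here $\delta$ is the dimension of the trapped set. There is no randomness and there are no exceptional frequencies. For every other potential we obtain an explicit bound, strictly smaller than that of Faure and Weich. Both results come from a \textbf{sharp large sieve inequality}. It also gives the fractal uncertainty principle with the \textbf{optimal exponent} $\frac{1-\delta}2$ between a fiber of the trapped set and an arbitrary $\delta$-regular set.
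\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns $\R$-extensions of one dimensional iterated function systems, a simple model of open hyperbolic flows. Such a system is given by contractions with expansion rate $J$, a roof function $\tau$ and a potential $V$. Its $\nu$-th Fourier mode evolves by a transfer operator $\mathcal L_\nu$, and $\gam{asympt}$ is the upper limit of the logarithm of its spectral radius as $\nu\to\infty$. If different orbits carried independent phases, one would find
\[
\gam{asympt}=\gam{conj}:=\tfrac12\Pr(2(V-J)).
\]
Faure and Weich \cite[Appendix C]{FW}, following Dolgopyat and Pollicott \cite{DP}, conjecture this for generic systems. Their upper bound exceeds $\gam{conj}$ by a quarter of an averaged expansion rate.

Section \ref{s:model} describes the model and the hypothesis. The hypothesis holds as soon as $\tau$ and $J$ are both minimally captive in the sense of \cite{AFW,FW}. It also covers affine maps with a suitable nonlinear roof function.

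Section \ref{s:results} states the results. Theorem \ref{t:main} gives $\gam{asympt}\le\gamma_*$ for an explicit $\gamma_*$, with a polynomial bound on the resolvent. One has $\gamma_*=\gam{conj}$ when $V-(1-\frac\delta2)J$ is constant. Theorem \ref{t:sieve} is the underlying large sieve inequality. Neither theorem uses a group structure or analyticity, and $\tau$ need not be related to $J$.

Sections \ref{s:blocks} to \ref{s:final} contain the proofs. Apart from standard thermodynamic formalism, the only external input for the two theorems is Shmerkin's inverse theorem for convolutions \cite{Sh}. Appendix \ref{s:examples} gives explicit examples, and Appendix \ref{s:compare} compares $\gamma_*$ with the earlier bounds.

Two parts of the conjecture are not proved here: the lower bound $\gam{asympt}\ge\gam{conj}$, and the upper bound for potentials with $\gamma_*>\gam{conj}$.

\section{The model}\label{s:model}

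\subsection{Iterated function system}

We use the setting of \cite[Section 2]{FW}. Let $I$ be the union of finitely many disjoint compact intervals $I_i$, at least two, and let $i\rightsquigarrow j$ be a primitive adjacency relation. For $i\rightsquigarrow j$ let $\phi_{ij}:I_i\to\operatorname{Int}I_j$ be $C^\infty$ with $0<|\phi_{ij}'|<1$. The images of these maps are assumed to be disjoint. On their union, $J$ is defined by $J\circ\phi_{ij}=-\log|\phi'_{ij}|$.

A \emph{word} of length $|a|=n$ is an admissible sequence $a=(a_0,\dots,a_n)$. We put
\[
\phi_a=\phi_{a_{n-1}a_n}\circ\dots\circ\phi_{a_0a_1},\quad I_a=\phi_a(I_{a_0}),\quad r_a=\max|\phi_a'|,\quad S_ag=\sum_{l=1}^n g\circ\phi_{(a_0,\dots,a_l)}.
\]
If $b$ starts with the last letter of $a$, the concatenation $ab$ is the word with $\phi_{ab}=\phi_b\circ\phi_a$. It has prefix $a$ and suffix $b$. The trapped set $K=\bigcap_n\bigcup_{|a|=n}I_a$ has dimension $\delta\in(0,1)$, given by $\Pr(-\delta J)=0$, where $\Pr$ is the topological pressure.

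We write $A\asymp B$ when $A/B$ lies between two positive constants. Bounded distortion gives $|\phi_a'|\asymp r_a$, $|\phi_a^{(k)}|\le C_kr_a$ and $|(S_ag)^{(k)}|\le C_{k,g}$ for smooth $g$ and $k\ge1$. These derivatives of $S_ag$ are also defined for infinite words $a=(a_0,a_1,\dots)$. The chain rule
\begin{equation}\label{e:chain}
(S_{ab}g)^{(k)}=(S_ag)^{(k)}+(\phi_a')^k\cdot(S_bg)^{(k)}\circ\phi_a
\end{equation}
holds for $k=1$, and for $k=2$ if the maps are affine. By disjointness of the images,
\begin{equation}\label{e:overlap}
\text{an interval of length $r$ meets $O(1)$ of the $I_a$ with $r_a\asymp r$.}
\end{equation}

Let $\theta_0=\min(\frac14,\min|\phi_{ij}'|)$. For $p\in K\cap I_i$ and $|\lambda|>\theta_0$, let $Y(\lambda,p)$ be the set of words $y$ starting at $i$ such that $|\lambda\phi_y'(p)|\le1$ and no proper prefix has this property. Every infinite word starting at $i$ has exactly one prefix in $Y(\lambda,p)$. These words satisfy $\theta_0<|\lambda\phi_y'(p)|\le1$, and there are $O(|\lambda|)$ of them.

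\subsection{The transfer operator}

Let $\tau,V$ be smooth real functions and $\psi=V-J$. The transpose of $\mathcal L_\nu u=e^{i\nu\tau+V}u\circ\phi^{-1}$ is
\[
\M_\nu f(x)=\sum_{j:\,i\rightsquigarrow j}e^{(\psi+i\nu\tau)(\phi_{ij}x)}f(\phi_{ij}x),\qquad x\in I_i .
\]
The Ruelle resonances are the eigenvalues of $\mathcal L_\nu$, conjugated by a cutoff, on $H^{-m}$ for large $m$. If $r(\nu)$ is their largest modulus, then $\gam{asympt}=\limsup_{\nu\to\infty}\log r(\nu)$.

Every nonzero resonance is an eigenvalue of $\M_\nu$ on $C^1(I)$. Indeed the transposed eigenfunction lies in $H^m$. Divided by the cutoff, it is a $C^1$ eigenfunction of $\M_\nu$ near $K$, and the eigenvalue equation extends it to $I$.

\subsection{Captivity}

Put $\zeta_a=(S_a\tau)'$. For $p\in K\cap I_i$ let $Z_p$ be the set of values $\zeta_a(p)$, for $a$ an infinite word starting at $i$. Up to sign, $Z_p$ is the fiber over $p$ of the trapped set in phase space.

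\begin{defn}
A smooth function $g$ is \textbf{partially captive of order $k$} if for every $\epsilon>0$ there is $C_\epsilon$ such that, for all $p\in K$, $t\in\R$ and $|\lambda|>\theta_0$,
\[
\#\bigl\{y\in Y(\lambda,p):\ |(S_yg)^{(k)}(p)-t|\le|\lambda|^{-k}\bigr\}\le C_\epsilon|\lambda|^\epsilon .
\]
\end{defn}

For $k=1$ this is a variant of conditions of Tsujii \cite{Ts1} and Faure \cite{Fa}. It follows from minimal captivity (Lemma \ref{l:sep}).

\begin{assumption}\label{a}
One of the following holds.
\begin{itemize}
\item[\rm(N)] Both $\tau$ and $J$ are partially captive of order $1$.
\item[\rm(A)] The maps $\phi_{ij}$ are affine and $\tau$ is partially captive of order $2$.
\end{itemize}
\end{assumption}

\section{The main results}\label{s:results}

For $\gamma\in\R$ put
\[
s_1(\gamma)=\sup_\mu\frac{h_\mu+\int\psi\,d\mu-\gamma}{\int J\,d\mu},\qquad s_2(\gamma)=\sup_\mu\frac{\int\psi\,d\mu-\gamma}{\int J\,d\mu},
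\]
where $\mu$ runs over the invariant probability measures on $K$ and $h_\mu$ is the entropy. Both functions are continuous and decrease strictly from $+\infty$ to $-\infty$. Define $\gamma_*$ by
\[
s_1(\gamma_*)+s_2(\gamma_*)=0 .
\]

\subsection{Theorems}

\begin{thm}[\textbf{Bound of the spectral radius and of the resolvent}]\label{t:main}
Under Assumption \ref{a}, $\gam{asympt}\le\gamma_*$. In particular, if $V-(1-\frac\delta2)J$ is constant, then
\[
\gam{asympt}\le\tfrac12\Pr(2(V-J)).
\]
More precisely, for every $\gamma>\gamma_*$ there are $C,\nu_0$ such that
\[
\|(z-\M_\nu)^{-1}\|_{C^1(I)\to C^1(I)}\le\nu^C\qquad\text{for all }\nu\ge\nu_0,\ |z|\ge e^\gamma .
\]
\end{thm}

\paragraph{Earlier results.}
\begin{itemize}
\item One always has $\gam{asympt}\le\gam{Gibbs}:=\Pr(\psi)$. Dolgopyat's method gains a small amount under a non-integrability condition \cite{Do,Na}.
\item Under minimal captivity, $\gam{asympt}\le\gam{sc}:=\sup_\mu\int(V-\frac12J)\,d\mu$ by \cite{AFW}.
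\item Let $\beta$ solve $\Pr(2\psi+\beta J)=2\Pr(\psi)$, and put $\langle J\rangle=(2\Pr(\psi)-\Pr(2\psi))/\beta$. Under minimal captivity, $\beta\ge\frac12$ and a pinching condition, \cite{FW} proves $\gam{asympt}\le\gam{up}:=\gam{conj}+\frac14\langle J\rangle$. Tsujii \cite{Ts2} has explicit bounds for generic closed expanding semiflows.
\item For convex cocompact hyperbolic surfaces, the corresponding conjecture is due to Jakobson and Naud \cite{JN}. Gaps have been obtained from fractal uncertainty and Fourier decay \cite{DZ,BD1,BD2,So}. Cohen and Dyatlov \cite{CD} recently found an explicit gap for $\delta$ near $\frac12$. These gaps are smaller than the conjectured one.
\end{itemize}

\begin{prop}\label{p:compare}
For every potential, $\gamma_*<\gam{Gibbs}$ and $\gamma_*<\gam{sc}$. If $\beta\ge\frac12$, then also $\gamma_*<\gam{up}$. If $V-(1-\frac\delta2)J$ is constant, then $\gamma_*=\gam{conj}$.
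\end{prop}

\subsection{Large sieve and fractal uncertainty principle}

Let $\varphi$ be a Lipschitz function and $s\ge0$ a number such that
\begin{equation}\label{e:gibbs}
\Pr(\varphi)=0,\qquad e^{S_a\varphi}\le Cr_a^s\quad\text{for all words }a.
\end{equation}
The Gibbs measure of $\varphi$ on bi-infinite words \cite{Bo} induces a probability measure $\mu_i$ on the infinite words starting at $i$, and a probability measure $m$ on $K$. They satisfy $\mu_{a_0}[a]\asymp m(I_a)\asymp e^{S_a\varphi}$, where $[a]$ is the set of infinite words with prefix $a$. Summing over $Y(\lambda,p)$ shows that $s\le1$.

\begin{defn}
Fix $C_0\ge1$. An \textbf{$s$-tree} of depth $n$ is a finite rooted tree with all leaves at level $n$, whose nodes $P$ carry a position $x_P\in\R$ and a mass $m_P>0$, subject to these conditions.
\begin{enumerate}
\item The root has position $0$ and mass $1$. The mass of an inner node is the sum of the masses of its children.
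\item Distinct nodes of level $k$ are at distance at least $2^{-k}/C_0$.
\item If $P'$ of level $k'$ descends from $P$ of level $k$, then $|x_{P'}-x_P|\le C_02^{-k}$ and $m_{P'}\le C_02^{-s(k'-k)}m_P$.
\end{enumerate}
We identify leaves with their positions, and write $x\in X$ for a leaf of the tree $X$.
\end{defn}

\begin{thm}[\textbf{Large sieve}]\label{t:sieve}
Under Assumption \ref{a} and \eqref{e:gibbs}, for every $\epsilon>0$ and $C_0$ there is $C$ with the following property. For every $s$-tree $X$ of depth $n$, every $p\in K\cap I_i$, every $\lambda$ with $\theta_02^n<|\lambda|\le2^n$ and every $f\in\ell^2(X)$,
\[
\int\Bigl|\sum_{x\in X}e^{i\lambda\zeta_a(p)x}m_x^{1/2}f_x\Bigr|^2d\mu_i(a)\le C2^{-(s-\epsilon)n}\sum_{x\in X}|f_x|^2 .
\]
\end{thm}

A single leaf of mass $2^{-sn}$ shows that the exponent cannot be improved.

Let $\mathcal F_h$ be the unitary Fourier transform with kernel $(2\pi h)^{-1/2}e^{ix\xi/h}$, and let $X(h)$ be the $h$-neighborhood of a set $X$. A compact set is \emph{$\delta$-regular} if it carries a measure giving mass $\asymp r^\delta$ to every ball of radius $r\le1$ centered on the set.

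\begin{cor}[\textbf{Optimal fractal uncertainty principle}]
Under Assumption \ref{a}, for every compact $\delta$-regular set $X\subset\R$, every $p\in K$ and every $\epsilon>0$,
\[
\|1_{Z_p(h)}\mathcal F_h1_{X(h)}\|_{L^2\to L^2}\le Ch^{\frac{1-\delta}2-\epsilon},\qquad0<h<1 .
\]
\end{cor}

\begin{proof}
Take $\varphi=-\delta J$, $s=\delta$ and $\lambda=1/h$. After a translation, the cubes of Christ \cite{Ch} turn $X$ into a $\delta$-tree with $m_x\asymp h^\delta$. For $y\in Y(\lambda,p)$ we have $\mu_i[y]\asymp h^\delta$. By Theorem \ref{t:sieve} and \eqref{e:discrete} below, the matrix $(e^{i\zeta_y(p)x/h})_{y,x}$ has norm $O(h^{-\delta/2-\epsilon})$. Write the points of the two neighborhoods as $\zeta_y(p)+hu$ and $x+hv$ with $u,v$ bounded. For fixed $u,v$ this multiplies rows and columns by phases. Integration in $u,v$ gives the factor $h^{1/2}$.
\end{proof}

Testing the adjoint on a bump of width $h$ shows that $\frac{1-\delta}2$ is optimal. Some nonlinearity is needed, since Dyatlov and Jin \cite{DJ} give arithmetic Cantor sets with a smaller exponent. They also give special alphabets which attain $\frac{1-\delta}2$ along $h=(2\pi M^k)^{-1}$, where $M$ is the base.

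\subsection{Sketch of the proof}

Suppose that the operators of Theorem \ref{t:sieve} exceed the claimed norm by a factor $2^{\eta n}$, with $\eta>0$ maximal. Normalize them to have norm at most $2^{o(n)}$. Each of them factors into smaller operators of the same kind, separated by diagonal phases. This is the butterfly factorization of numerical analysis \cite{CDY}; its exact version for arithmetic Cantor sets underlies the submultiplicativity in \cite{DJ}. It shows that a nearly extremal vector must branch at almost every scale.

We then write each operator as one of small norm plus one whose columns have norm at most $2^{-dn}$. We prove that $d$ can always be increased by a fixed amount, which is absurd.

The gain comes from two consecutive factors. They depend on the preceding part of the orbit through two real parameters. The phase between them is more sensitive to these parameters than the factors are. So there are many past orbits that give the same two factors but very different phases. Averaging over them produces cancellation.

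That cancellation comes from flattening under repeated convolution, as in \cite{Ho,Sh,RS,Kh}. The use of nonlinearity is in the spirit of \cite{BD1}. Arguing on an extremal exponent is reminiscent of \cite{Sh,Or}, and the choice of scale in Section \ref{s:iteration} is an entropy decrement argument, compare \cite{Ta}.

\section{Blocks and their factorization}\label{s:blocks}

Fix $\varphi$, $s$ and $C_0$. Let $A(n)\le1$ be the supremum of the norms of the operators in Theorem \ref{t:sieve} at depth $n$. Define $\eta\le\frac12$ by
\[
\limsup_{n\to\infty}\tfrac1n\log_2A(n)=\eta-\tfrac s2 .
\]
The theorem says that $\eta\le0$. \emph{In Sections \ref{s:blocks} to \ref{s:iteration} we assume $\eta>0$.}

\subsection{Blocks}

For $(\lambda,p,X)$ as in Theorem \ref{t:sieve}, the \textbf{block of order $n$} is the operator $T=T(\lambda,p,X):\ell^2(X)\to L^2(\mu_i)$ with kernel
\[
T(a,x)=2^{(s/2-\eta)n}e^{i\lambda\zeta_a(p)x}m_x^{1/2}.
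\]
Thus $\|T\|\le2^{o(n)}$ uniformly over all blocks, and no bound $2^{-\epsilon n}$ holds for all blocks of large order. For $0\le l\le n$ put $Y_l=Y(\lambda2^{l-n},p)$, so that $r_y\asymp2^{-l}$ on $Y_l$. The \textbf{discrete block} $\hat T:\ell^2(X)\to\ell^2(Y_n)$ is
\[
\hat T(y,x)=2^{(s/2-\eta)n}\mu_i[y]^{1/2}e^{i\lambda\zeta_y(p)x}m_x^{1/2}.
\]
It has $O(2^n)$ rows and columns, and
\begin{equation}\label{e:rows}
\text{each row and each column of $\hat T$ has norm at most $C2^{-\eta n}$.}
\end{equation}

We write $M\in\D(e,f)$ if $M=M'+M''$, where $\|M'\|\le e$ and every column of $M''$ has norm at most $f$. For a direct sum, this means that each summand is in $\D(e,f)$.

We write $M\sim\tilde M$ if the kernels satisfy
\[
M(a,x)=\tilde M(a,x)\,u(a)v(x)\exp\Bigl(i\sum_lu_l(a)v_l(x)\Bigr),
\]
where $|u|,|v|\asymp1$ and there are $O(1)$ functions $u_l,v_l$, all of size $O(1)$. Expanding the exponential gives $M=\sum_kD_k\tilde MD_k'$, with multiplication operators such that $\sum\|D_k\|\|D'_k\|\le C$. So $\sim$ preserves norms and the classes $\D(e,f)$, up to constant factors. It is compatible with multiplying rows or columns by given functions.

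For $a\in[y]$ and $y\in Y_n$ we have $\lambda(\zeta_a(p)-\zeta_y(p))=O(1)$. Hence
\begin{equation}\label{e:discrete}
T\sim\iota\hat T,
\end{equation}
where $\iota$ is the isometry sending the basis vector $\mathbf e_y$ to $\mu_i[y]^{-1/2}1_{[y]}$. We therefore pass freely between $T$ and $\hat T$. The same holds for any other partition into cylinders $[y]$ with $r_y\asymp2^{-n}$.

\subsection{Factorization}

Let $n=n_1+n_2$. Let $X_{n_2}$ be the tree $X$ cut at level $n_2$. For a node $P$ of level $n_2$, let $X^P$ be the tree of its descendants $P'$, with positions $2^{n_2}(x_{P'}-x_P)$ and masses $m_{P'}/m_P$. These are $s$-trees with the same $C_0$. A leaf of $X$ is a pair $(P,\xi)$ with $\xi\in X^P$, and $x=x_P+2^{-n_2}\xi$.

An infinite word is written $a=ya'$ with $y\in Y_{n_1}$. On $[y]$, the measure $\mu_i$ has density $\asymp\mu_i[y]$ with respect to $d\mu_{a_0'}(a')$. Multiplying by the square root of this density identifies $L^2(\mu_i)$ with a direct sum over $y$ of spaces $L^2(\mu_{a'_0})$.

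\begin{lem}[\textbf{Factorization}]\label{l:factor}
We have $T\sim T_2UT_1$, where
\[
T_1=\bigoplus_P\hat T(\lambda2^{-n_2},p,X^P),\qquad T_2=\bigoplus_{y\in Y_{n_1}}T(\lambda\phi_y'(p),\phi_y(p),X_{n_2}),
\]
and $U$ is the diagonal matrix with entries $e^{i\lambda\zeta_y(p)x_P}$, indexed by the pairs $(y,P)$. The summands, denoted $\hat T^P$ and $T^y$, are blocks of orders $n_1$ and $n_2$.
\end{lem}

\begin{proof}
By \eqref{e:chain}, with $\lambda'=\lambda\phi_y'(p)$ and $p'=\phi_y(p)$,
\[
\lambda\zeta_a(p)x=\lambda'\zeta_{a'}(p')x_P+\lambda\zeta_y(p)x_P+\lambda2^{-n_2}\zeta_y(p)\xi+\lambda'2^{-n_2}\zeta_{a'}(p')\xi .
\]
By the definition of $Y_{n_1}$ we have $\theta_02^{n_2}<|\lambda'|\le2^{n_2}$. So the last term is a bounded function of the row times a bounded function of the column. The other three are the phases of $T_2$, $U$ and $T_1$.
\end{proof}

Each entry of $T_2UT_1$ is a single product of three entries. A column of $T_1$ involves only one $P$, and $T_2$ sends different $y$ to orthogonal spaces. The same is true of any operators with these direct sum structures. Hence, for such operators of norm at most $2^{o(n)}$ and for $e_1,e_2\le1$,
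\begin{equation}\label{e:product}
T_1\in\D(e_1,f_1),\ \ T_2\in\D(e_2,f_2)\quad\Longrightarrow\quad T_2UT_1\in\D\bigl(2^{o(n)}(e_1+e_2),f_1f_2\bigr).
\end{equation}

\subsection{Small sets of rows and columns}

Let $B\subset Y_n$. An integer interval $[l_1,l_2]\subset[0,n]$ is a \textbf{thin window} for $B$ if each word of $Y_{l_1}$ has at most $2^{\eta(l_2-l_1)}$ extensions in $Y_{l_2}$ that are prefixes of words of $B$.

\begin{lem}\label{l:thin}
Let $T$ be a block of order $n$, and $0\le l\le n$.
\begin{enumerate}
\item[\rm(a)] If the words of $B$ have at most $q$ prefixes in $Y_l$, then $\|1_B\hat T\|\le q^{1/2}2^{-\eta l+o(n)}$.
\item[\rm(b)] If $H$ is an interval of length $O(2^{-l})$, then $\|T1_H\|\le2^{-\eta l+o(n)}$.
\item[\rm(c)] For each $\theta>0$ there are $D_1,C$ such that the following holds. If $B$ has non-overlapping thin windows, each of length at least $D_1$ and of total length at least $\theta n$, then $\|1_B\hat T\|\le C2^{-\eta\theta n/4}$.
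\end{enumerate}
\end{lem}

\begin{proof}
Let $B'\subset Y_{n_1}$ be the set of prefixes of $B$, and $B_y=\{y':yy'\in B\}$. Lemma \ref{l:factor} gives
\begin{equation}\label{e:restricted}
\|1_B\hat T\|\le C\max_P\|1_{B'}\hat T^P\|\,\max_y\|1_{B_y}\hat T^y\| .
\end{equation}
For (a), take $n_1=l$ and use \eqref{e:rows}. For (b), take $n_2=l$; only $O(1)$ nodes $P$, hence $O(1)$ columns of each $T^y$, are involved.

For (c), apply \eqref{e:restricted} successively at the endpoints of the windows. This is legitimate because the words of level $l$ for $T^y$ are exactly the $y'$ with $yy'\in Y_{n_1+l}$. By \eqref{e:rows}, a window of length $D$ contributes at most $C2^{-\eta D/2}$. A gap of length $G$ contributes at most $C_\theta2^{\eta\theta G/8}$. Choose $D_1$ so that the constants coming from one window and one gap are at most $2^{\eta D_1/8}$. The product is then at most $C2^{\eta\theta n/8-3\eta\theta n/8}$.
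\end{proof}

\section{Oscillatory multipliers}

We use the following case of \cite[Theorem 2.1]{Sh}. Here $\|\cdot\|_2$ is the $\ell^2$ norm of a finitely supported measure.

\begin{thm}[\textbf{Shmerkin's inverse theorem}]\label{t:inverse}
Given $\rho>0$ and $D_0$, there are an integer $D\ge D_0$ and $\epsilon_1>0$ such that the following holds for all large multiples $n$ of $D$. Let $\pi_1,\pi_2$ be probability measures on $2^{-n}\mathbb Z/\mathbb Z$ with $\|\pi_1*\pi_2\|_2\ge2^{-\epsilon_1n}\|\pi_1\|_2$. After translating the measures, there are sets $A_i\subset\operatorname{supp}\pi_i$ and integers $R_{i,j}$, $0\le j<n/D$, such that:
\begin{enumerate}
\item $\|1_{A_1}\pi_1\|_2\ge2^{-\rho n}\|\pi_1\|_2$, and $\pi_1$ is constant on $A_1$ up to a factor $2$;
\item $\pi_2(A_2)\ge2^{-\rho n}$;
\item each dyadic interval of length $2^{-jD}$ meeting $A_i$ contains exactly $R_{i,j}$ dyadic intervals of length $2^{-(j+1)D}$ meeting $A_i$;
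\item for each $j$, either $R_{2,j}=1$ or $R_{1,j}\ge2^{(1-\rho)D}$.
\end{enumerate}
\end{thm}

Put $k=1$ in case (N) and $k=2$ in case (A). We identify a function on rows with the corresponding multiplication operator, and write $\hat\omega(g)=\int e^{itg}d\omega(t)$.

\begin{lem}\label{l:flat}
For every $\theta\in(0,1]$ there is $\epsilon>0$ such that the following holds for blocks of large order $n$. Let $\omega$ be a complex measure of total variation at most $1$ on $[-C2^n,C2^n]$, with
\[
(|\omega|\times|\omega|)\{|t-t'|\le1\}\le2^{-\theta n}.
\]
Put $g_y=(S_y\tau)^{(k)}(p)$ and $F(y)=\hat\omega(g_y)$. Then $\|F\hat T\|^2\le2^{-\epsilon n}$.
\end{lem}

\begin{proof}
Let $\rho=\eta\theta/50$, and let $D_0$ be large in terms of $\theta$ and the system. Take $D,\epsilon_1$ from Theorem \ref{t:inverse}, and put $l_0=\lceil1/\epsilon_1\rceil$ and $\epsilon=\min(\rho,\theta/(8l_0))$.

Suppose that $\|f\|=1$ and $\|F\hat Tf\|^2>2^{-\epsilon n}$. The measure $|\hat Tf|^2$ on $Y_n$ has total mass between $2^{-\epsilon n}$ and $2^{o(n)}$. Let $\pi$ be its normalized image under $y\mapsto g_y$. Let $\tilde\omega$ be the image of $|\omega|\times|\omega|$ under $(t,t')\mapsto t-t'$. Then
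\[
2^{-2\epsilon n}\le\int|\hat\omega|^2d\pi\le\int|\hat\pi|\,d\tilde\omega .
\]
By Cauchy--Schwarz, $\tilde\omega$ gives mass $O(2^{-\theta n})$ to every unit interval.

Translate $\pi$ and rescale it by a fixed power of $2$ so that it lives in $[0,\frac12]$. Let $\pi_0$ be its discretization on $2^{-n'}\mathbb Z/\mathbb Z$, where $n'=D\lfloor n/D\rfloor$. H\"older's inequality and the classical large sieve give, for $l\le l_0$,
\[
2^{-4\epsilon ln}\le C2^{-\theta n}\sum_{|j|\le C2^n}\sup_{[j,j+1]}|\hat\pi|^{2l}\le C2^{(1-\theta)n}\|\pi_0^{*l}\|_2^2 .
\]
Hence $\|\pi_0^{*l}\|_2^2\ge c\,2^{-(1-\theta/2)n}$. Every probability measure on the grid has norm between $2^{-n'/2}$ and $1$. So for some $l\le l_0$, Theorem \ref{t:inverse} applies to $\pi_1=\pi_0^{*l}$ and $\pi_2=\pi_0$.

Since $\|1_{A_1}\pi_1\|_2^2\le2/\#A_1$, we get
\[
\prod_jR_{1,j}=\#A_1\le C2^{(1-\theta/2+2\rho)n}.
\]
As $(1-\theta/2+2\rho)/(1-\rho)<1-\theta/4$, we have $R_{2,j}=1$ for at least $\theta n/(4D)$ indices $j$, even after discarding $O(1)$ of them. Let $B$ be the set of rows corresponding to $A_2$. Then
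\begin{equation}\label{e:heavy}
\|1_B\hat Tf\|^2\ge2^{-(\rho+\epsilon)n}\ge2^{-\eta\theta n/25}.
\end{equation}

Undo the rescaling. Each of the indices above gives an interval $[b,b+D]\subset[0,n]$ with the following property: in any interval of length $2^{-b}$, the values $g_y$, $y\in B$, are covered by $O(1)$ intervals of length $2^{-b-D}$. In this paragraph and the next, constants do not depend on $D$.

Put $l_1=\lceil b/k\rceil$ and $l_2=\lfloor(b+D)/k\rfloor$, and let $u\in Y_{l_1}$. By \eqref{e:chain}, $g_y=g_u+O(2^{-b})$ for all extensions $y$ of $u$. So if $uu'\in Y_{l_2}$ is a prefix of a word of $B$, then $g_{uu'}$ lies in one of $O(1)$ intervals of length $2^{-kl_2}$. By \eqref{e:chain} again, $(S_{u'}\tau)^{(k)}(\phi_up)$ lies in one of $O(1)$ intervals of length $2^{-k(l_2-l_1)}$. Partial captivity leaves at most $C2^{\eta(l_2-l_1)/2}$ choices for $u'$.

For large $D_0$, the window $[l_1,l_2]$ is therefore thin, and its length is at least $2D/5$. These windows do not overlap and have total length at least $\theta n/10$. Lemma \ref{l:thin}(c) gives $\|1_B\hat T\|^2\le C2^{-\eta\theta n/20}$, contradicting \eqref{e:heavy}.
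\end{proof}

\begin{defn}
A finitely supported complex measure $\omega$ on $[-1,1]^2$, with coordinates $\sigma=(\sigma_1,\sigma_2)$, is \textbf{$R$-spread} if it has total variation at most $1$ and $|\omega|$ gives mass at most $R^{-\eta/10}$ to every disc of radius $R^{-1/4}$. In case (A) we also require $\sigma_1=0$ on its support.
\end{defn}

Put $v_y=(\zeta_y(p),\zeta_y'(p))\in\R^2$.

\begin{prop}[\textbf{Oscillation}]\label{p:osc}
There is $\epsilon_0\in(0,\eta/50]$ such that the following holds for blocks of large order $n$, with $R=2^n$. If $\omega$ is $R$-spread and $R^{-1/50}\le|h|\le2C_0$, then
\[
\|F\hat T\|\le R^{-\epsilon_0},\qquad\text{where }F(y)=\int e^{iRh\,\sigma\cdot v_y}d\omega(\sigma).
\]
\end{prop}

\begin{proof}
In case (A), apply Lemma \ref{l:flat} with $\theta=\eta/10$ to the image of $\omega$ under $\sigma\mapsto Rh\sigma_2$.

In case (N), let $l=\lceil3n/5\rceil$ and write $y=uy'$ with $u\in Y_l$. Put $\kappa_u=\phi_u''(p)/\phi_u'(p)=-(S_uJ)'(p)$. Differentiating \eqref{e:chain} gives
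\[
v_y=v_u+\phi_u'(p)\,\zeta_{y'}(\phi_up)\,(1,\kappa_u)+O(2^{-2l}).
\]
Let $\Lambda_u(\sigma)=Rh\phi_u'(p)(\sigma_1+\kappa_u\sigma_2)$, which is $O(2^{n-l})$. Let $\omega_u$ be the image of $e^{iRh\,\sigma\cdot v_u}\omega$ under $\Lambda_u$. Then
\begin{equation}\label{e:linear}
F(uy')=\hat\omega_u\bigl(\zeta_{y'}(\phi_up)\bigr)+O(R^{-1/5}).
\end{equation}
Put $E_u=(|\omega|\times|\omega|)\{|\Lambda_u(\sigma-\sigma')|\le1\}$.

Fix $\sigma,\sigma'$ with $|\sigma-\sigma'|>R^{-1/4}$. Since $\kappa_u$ is bounded, the condition $|\Lambda_u(\sigma-\sigma')|\le1$ confines $\kappa_u$ to an interval of length $CR^{-2/5+1/50+1/4}\le R^{-1/8}$. By partial captivity of $J$, such $u$ have $R^{o(1)}$ prefixes in $Y_{\lfloor n/8\rfloor}$. For a unit vector $f$, Lemma \ref{l:thin}(a) shows that the corresponding rows have $|\hat Tf|^2$-mass at most $R^{-\eta/4+o(1)}$. The pairs with $|\sigma-\sigma'|\le R^{-1/4}$ have measure at most $R^{-\eta/10}$. Therefore
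\[
\sum_{y=uy'}E_u|\hat Tf(y)|^2\le R^{-\eta/10+o(1)}.
\]
So the rows with $E_u>R^{-\eta/20}$ form an operator of norm at most $R^{-\eta/40+o(1)}$.

For the other rows, factor $T$ with $n_1=l$. In view of \eqref{e:linear}, it suffices to apply Lemma \ref{l:flat}, with $\theta=\eta/20$, to each block $T^u$ and the measure $\omega_u$. These blocks have order $n-l\ge n/3$, so we gain a fixed power of $R$.
\end{proof}

\section{An estimate for two consecutive blocks}

Let $n_1\le n_2$ and $R=2^{n_1}$. Factor a block as $T(c2^{n_1+n_2},p,X)\sim T_2UT_1$. For $\sigma\in[-1,1]^2$, let $U_\sigma$ be $U$ multiplied by the diagonal matrix with entries $e^{iRx_P\,\sigma\cdot v_y}$. A small change of $(c,p)$ affects only this middle factor.

\begin{lem}\label{l:change}
Let $T(\tilde c2^{n_1+n_2},\tilde p,X)$ be a block with $\tilde p$ in the same interval $I_i$ as $p$, and $|\tilde c-c|,|\tilde p-p|\le2^{-n_2}$. If $\sigma=2^{n_2}(\tilde c-c,\,c(\tilde p-p))+O(R^{-1})$, then
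\[
T(\tilde c2^{n_1+n_2},\tilde p,X)\sim T_2U_\sigma T_1 .
\]
\end{lem}

\begin{proof}
Put $\Delta_a=2^{n_1+n_2}(\tilde c\zeta_a(\tilde p)-c\zeta_a(p))$. For $a\in[y]$, $y\in Y_{n_1}$, the phases of the two blocks differ by
\[
\Delta_ax=\Delta_yx_P+2^{-n_2}\Delta_y\,\xi+(\Delta_a-\Delta_y)x .
\]
Since $\|\zeta_a-\zeta_y\|_{C^1}=O(2^{-n_1})$, we have $\Delta_a-\Delta_y=O(1)$. Taylor's formula and $n_1\le n_2$ give $\Delta_y=R\,\sigma\cdot v_y+O(1)$, and so $2^{-n_2}\Delta_y=O(1)$. Thus $\Delta_ax$ equals $Rx_P\,\sigma\cdot v_y$ up to three terms allowed by $\sim$.
\end{proof}

\begin{defn}
For $d\ge0$, \textbf{property $\mathbf P(d)$} holds if there is $\epsilon>0$ such that every block of sufficiently large order $n$ belongs to $\D(2^{-\epsilon n},2^{-dn})$.
\end{defn}

In the next statement it is essential that the gain $\epsilon_0$ does not depend on $d$.

\begin{prop}[\textbf{Gain on average}]\label{p:gain}
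Assume $\mathbf P(d)$ and fix $L$. There is $\epsilon>0$ such that the following holds for $n_1$ large and $n_1\le n_2\le Ln_1$. For each node $P$ of level $n_2$, let $\mathcal C_P$ be a set of leaves of $X^P$, and let $\omega_P$ be a nonnegative $R$-spread measure. Put $\mathcal C=\{(P,\xi):\xi\in\mathcal C_P\}$. Then there are operators $G_\sigma$ with $\|T_2U_\sigma T_11_{\mathcal C}-G_\sigma\|\le R^{-\epsilon}$ for all $\sigma$, such that for every $P$
\[
\int\sum_{\xi\in\mathcal C_P}\|G_\sigma\mathbf e_{P,\xi}\|^2\,d\omega_P(\sigma)\le R^{-\epsilon_0/2}\,4^{-d(n_1+n_2)}\,\#\mathcal C_P .
\]
\end{prop}

\begin{proof}
Put $f_i=2^{-dn_i}$. Call an operator \emph{small} if its norm is at most a fixed negative power of $R$, which may depend on $d$. All blocks that occur have norm at most $R^{o(1)}$. For an operator $M$, let $\Pi(M)$ be the spectral projector of $MM^*$ on $[R^{-\epsilon_0/4},\infty)$. Then
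\begin{equation}\label{e:proj}
\|(1-\Pi(M))M\|\le R^{-\epsilon_0/8},\qquad\Pi(M)=MW=W^*M^*\ \text{ with }\|W\|\le R^{\epsilon_0/8}.
\end{equation}

\emph{Step 1: preparation.} By $\mathbf P(d)$, each $T^y$ differs by a small operator from some $B^y$ whose columns have norm at most $f_2$. Put $B=\bigoplus B^y$. Likewise each $\hat T^P$ differs by a small operator from some $M^P$ whose columns have norm at most $f_1$. Put
\[
A^P=\Pi(\hat T^P)M^P1_{\mathcal C_P},\qquad A=\bigoplus_PA^P .
\]
Then $T_11_{\mathcal C}-A$ is small, and the columns of $A$ have norm at most $f_1$. By \eqref{e:proj}, every multiplier $F$ of Proposition \ref{p:osc} satisfies
\begin{equation}\label{e:FA}
\|FA^P\|\le R^{-7\epsilon_0/8+o(1)}.
\end{equation}

The rows of $A$ of norm less than $R^{-1}$ form a small operator, because each $A^P$ has $O(R)$ rows. Sort the other rows into $O(n_1)$ classes by the dyadic size of their squared norm. Restricting to a class preserves \eqref{e:FA} and the bound on columns. We treat each class separately and add the resulting operators $G_\sigma$, at a cost $R^{o(1)}$. So we may assume that all nonzero diagonal entries of all the matrices $Q^P=A^P(A^P)^*$ lie in one interval $[g,2g]$.

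\emph{Step 2: the operator $G_\sigma$.} Define
\[
G_\sigma=\Pi(T_2U_\sigma A)\,BU_\sigma A .
\]
By \eqref{e:proj}, $T_2U_\sigma A-G_\sigma$ is small, and the integral in the statement is at most $R^{\epsilon_0/4}\Sigma$, where
\[
\Sigma=\int\sum_{\xi\in\mathcal C_P}\|A^*U_\sigma^*T_2^*BU_\sigma A\,\mathbf e_{P,\xi}\|^2d\omega_P(\sigma).
\]
Let $E^y=(T^y)^*B^y$. Call $P'$ \emph{near} if $|x_{P'}-x_P|<R^{-1/50}$. Since $\|B^y\mathbf e_P\|\le f_2$, Lemma \ref{l:thin}(b) gives
\begin{equation}\label{e:E}
\sum_{P'}|E^y_{P'P}|^2\le R^{o(1)}f_2^2,\qquad\sum_{P'\text{ near}}|E^y_{P'P}|^2\le R^{-2\epsilon_0+o(1)}f_2^2 .
\end{equation}

The $P'$ component of the vector in $\Sigma$ is $(A^{P'})^*HA^P\mathbf e_\xi$, where $H$ is diagonal with entries $\overline{U_\sigma(y,P')}E^y_{P'P}U_\sigma(y,P)$. Summing its squared norm over $\xi$ gives $\operatorname{Tr}(Q^{P'}HQ^PH^*)$. We expand this trace, integrate in $\sigma$, and then take absolute values:
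\[
\Sigma\le\sum_{P',y,y'}|Q^{P'}_{y'y}|\,|E^y_{P'P}|\,|Q^P_{yy'}|\,|E^{y'}_{P'P}|\,|F_{P',y}(y')|,
\]
where
\[
F_{P',y}(y')=\int e^{iR(x_{P'}-x_P)\,\sigma\cdot(v_{y'}-v_y)}d\omega_P(\sigma).
\]
If $P'$ is not near, then $F_{P',y}$ is a multiplier of Proposition \ref{p:osc}, the factor involving $v_y$ being absorbed in the measure.

\emph{Step 3: Cauchy--Schwarz.} Only those $y'$ with $Q^P_{y'y'}\ne0$ contribute, and there are at most $g^{-1}\operatorname{Tr}Q^P$ of them. Summing over these $y'$ only, we have $\Sigma^2\le\Sigma_1\Sigma_2$ with
\[
\Sigma_1=\sum_{P',y}|E^y_{P'P}|^2\sum_{y'}|F_{P',y}(y')Q^P_{y'y}|^2,\qquad\Sigma_2=\sum_{P',y'}|E^{y'}_{P'P}|^2\sum_y|Q^{P'}_{y'y}|^2 .
\]
The inner sum in $\Sigma_1$ is at most $\|F_{P',y}A^P\|^2Q^P_{yy}$. We use \eqref{e:FA} when $P'$ is not near, and $|F_{P',y}|\le1$ when it is. With \eqref{e:E} this gives
\[
\Sigma_1\le R^{-7\epsilon_0/4+o(1)}f_2^2\operatorname{Tr}Q^P .
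\]
The inner sum in $\Sigma_2$ is at most $\|A\|^2Q^{P'}_{y'y'}\le R^{o(1)}g$. Hence $\Sigma_2\le R^{o(1)}f_2^2\operatorname{Tr}Q^P$. Finally $\operatorname{Tr}Q^P\le f_1^2\,\#\mathcal C_P$, so
\[
R^{\epsilon_0/4}\Sigma\le R^{-5\epsilon_0/8+o(1)}f_1^2f_2^2\,\#\mathcal C_P .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{t:sieve}}\label{s:iteration}

Fix an integer $L$ with $\eta L/4>33/\epsilon_0+5$. Let $T$ be a block of large order $N$. Put $n=\lfloor N/(2L+4)\rfloor$ and $N'=N-Ln$. By Lemma \ref{l:factor},
\[
T\sim T_+UT_-,\qquad T_+=\bigoplus_{u\in Y_{Ln}}T^u,
\]
where the summands of $T_-$ have order $Ln$ and those of $T_+$ have order $N'$. The columns of $T_+$, which are also the rows of $T_-$, are the pairs $(u,b)$ with $b$ a node of level $N'$.

\begin{lem}[\textbf{Selection of columns}]\label{l:select}
Assume $\mathbf P(d)$. There are $\epsilon,C>0$ such that, for large $N$, every nonempty set $\B$ of columns of $T_+$ contains a set $\B'$ with $\#\B'\ge n^{-C}\#\B$ and with one of the properties
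\[
\text{\rm(a)}\ \ \|1_{\B'}T_-\|\le2^{-\epsilon n},\qquad\qquad\text{\rm(b)}\ \ T_+1_{\B'}\in\D\bigl(2^{-\epsilon n},\,C2^{-dN'-\epsilon_0n/2}\bigr).
\]
\end{lem}

\begin{proof}
In this proof $\lesssim$ and $\approx$ allow factors $n^C$. Put $R=2^{4n}$. Write $b=(P,\xi)$, where $P$ is the ancestor of $b$ at level $N'-4n$. For each $P$ there are $O(R)$ values of $\xi$.

The block $T^u$ has frequency $c_u2^{N'}$ and base point $p_u\in I_u$. We call $(c_u,p_u)$ the \emph{state} of $u$. In case (A), $c_u$ is a fixed multiple of a product of $O(n)$ slopes from a finite set, so it takes $\lesssim1$ values. Passing to a subset, we then assume that $c_u$ is constant on $\B$. For $1\le j\le L+3$, let $\Q_j(u)$ be the dyadic square of side $2^{-jn}$ containing the state of $u$. Let $\Q_0(u)$ be one fixed square containing all states.

\emph{Step 1: uniformization.} The \emph{$j$-pair} of a column $(u,P,\xi)$ is $(P,\Q_j(u))$, and its \emph{$j$-triple} is $(P,\Q_j(u),\xi)$. By pigeonholing, there are $\B_1\subset\B$ with $\#\B_1\approx\#\B$ and numbers $\alpha_j,\beta_j\ge1$ with the following property. Each column of $\B_1$ shares its $j$-pair with between $\alpha_j$ and $2\alpha_j$ columns of $\B$, and its $j$-triple with between $\beta_j$ and $2\beta_j$ columns of $\B$.

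From now on, pairs and triples are those of columns of $\B_1$. The number of $j$-pairs is $\approx\#\B/\alpha_j$, and the number of $j$-triples is $\approx\#\B/\beta_j$. Put $q_j=\alpha_j/\beta_j$. Each $j$-pair extends to at most $2q_j$ triples, and so does each $(j+1)$-pair. Each $j$-triple splits into $O(4^n)$ triples of index $j+1$. Together with \eqref{e:overlap}, this gives
\begin{equation}\label{e:counts}
1\lesssim q_j\lesssim R,\qquad q_{j+1}\lesssim q_j,\qquad\beta_j\lesssim4^n\beta_{j+1},\qquad\beta_L\le C .
\end{equation}

\emph{Step 2: choice of a scale.} If $\beta_0\le2^{\eta Ln}$, then $\B_1$ contains at most $2\beta_0$ rows of each summand of $T_-$. By \eqref{e:rows}, $\|1_{\B_1}T_-\|\le C2^{-\eta Ln/2}$, and (a) holds.

Otherwise \eqref{e:counts} shows that $\beta_j\ge2^{\eta n/2}\beta_{j+1}$ for at least $\eta L/4-1$ indices $j<L$. Also $\sum_{j<L}\log_R(q_j/q_{j+4})\le4+o(1)$, and each term is at least $-o(1)$. So at most $33/\epsilon_0$ terms exceed $\epsilon_0/8$. By the choice of $L$, some $j$ with $4\le j<L$ satisfies
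\begin{equation}\label{e:scale}
\frac{\alpha_{j+1}}{\alpha_j}=\frac{q_{j+1}\beta_{j+1}}{q_j\beta_j}\lesssim R^{-\eta/8},\qquad\frac{q_j}{q_{j+4}}\le R^{\epsilon_0/8}.
\end{equation}

\emph{Step 3: reduction to two consecutive blocks.} Put $n_1=4n$, $n_2=jn$ and $n_3=N'-n_1-n_2\ge n$. Factor $T^u\sim T_4^uU^uT_3^u$, where the summands of $T_4^u$ have order $n_3$. The summands of $T_3^u$ are indexed by the nodes $P_0$ of level $n_3$. They have frequency $c_u2^{n_1+n_2}$ and base point $p_u$, and the nodes of level $n_2$ in their trees are the nodes $P$.

In each square $\Q_j$ and each square $\Q_{j+4}$ met by $\B_1$, choose a state occurring in $\B_1$. For $u$ occurring in $\B_1$, let $(c,p)$ and $(\tilde c,\tilde p)$ be the states chosen in $\Q_j(u)$ and $\Q_{j+4}(u)$. Put
\[
\sigma_u=2^{n_2}(\tilde c-c,\,c(\tilde p-p)).
\]
This depends only on $\Q_{j+4}(u)$, and its first coordinate vanishes in case (A). By Lemma \ref{l:change} and \eqref{e:discrete}, we may replace the summand $P_0$ of $T_3^u$ by $T_2U_{\sigma_u}T_1$. Here the factorization is taken at $(c,p)$, so it depends only on $P_0$ and $\Q_j(u)$.

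Fix $P_0$ and $\Q_j$. For $P$ below $P_0$, let $\mathcal C_P$ be the set of $\xi$ such that $(P,\Q_j,\xi)$ is a triple. Thus $\#\mathcal C_P\le2q_j$. Let $\omega_P$ give mass $\alpha_{j+4}/(2\alpha_j)$ to the point $\sigma$ of each square $\Q_{j+4}\subset\Q_j$ such that $(P,\Q_{j+4})$ is a pair. Its total mass is at most $1$, and each square $\Q_{j+1}$ contributes at most $\alpha_{j+1}/\alpha_j$. A disc of radius $R^{-1/4}=2^{-n}$ in the $\sigma$ plane involves $O(1)$ such squares. By \eqref{e:scale}, $\omega_P$ is $R$-spread. Proposition \ref{p:gain} now provides operators $G_\sigma$.

\emph{Step 4: counting.} Call a $(j+4)$-triple \emph{bad} if
\[
\|G_\sigma\mathbf e_{P,\xi}\|^2>R^{-\epsilon_0/4}4^{-d(n_1+n_2)}.
\]
By Markov's inequality, each $j$-pair gives rise to at most $(2\alpha_j/\alpha_{j+4})R^{-\epsilon_0/4}\,2q_j$ bad triples. So the number of columns of $\B_1$ with a bad triple is
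\[
\lesssim\frac{\#\B}{\alpha_j}\cdot\frac{\alpha_j}{\alpha_{j+4}}R^{-\epsilon_0/4}q_j\cdot\beta_{j+4}=R^{-\epsilon_0/4}\frac{q_j}{q_{j+4}}\#\B\le R^{-\epsilon_0/8}\#\B .
\]
Let $\B'$ consist of the other columns of $\B_1$, so that $\#\B'\ge\frac12\#\B_1$. Restricted to $\B'$, each $T_3^u$ belongs to $\D(CR^{-\epsilon},CR^{-\epsilon_0/8}2^{-d(n_1+n_2)})$. Apply $\mathbf P(d)$ to $T_4^u$ and use \eqref{e:product}. This gives (b), with a smaller $\epsilon$.
\end{proof}

\begin{prop}\label{p:boot}
Let $d_0=\epsilon_0/(4L+10)$. Then $\mathbf P(d)$ implies $\mathbf P(d+d_0)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{l:select} to the set of all columns of $T_+$, remove $\B'$, and repeat. There are $O(2^N)$ columns, so the process stops after $n^{O(1)}$ steps. Let $\B_a$ and $\B_b$ be the unions of the sets of type (a) and (b).

The operator $T_+1_{\B_a}UT_-$ has norm at most $2^{-\epsilon n+o(n)}$. The sets of type (b) are disjoint, so their bounds on columns do not add up, and
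\[
T_+1_{\B_b}\in\D\bigl(2^{-\epsilon n+o(n)},\,C2^{-dN'-\epsilon_0n/2}\bigr).
\]
Apply $\mathbf P(d)$ to $T_-$ and use \eqref{e:product}. We obtain $T\in\D(2^{-\epsilon'N},C2^{-dN-\epsilon_0n/2})$ for some $\epsilon'>0$. For large $N$ we have $C2^{-\epsilon_0n/2}\le2^{-d_0N}$.
\end{proof}

Property $\mathbf P(0)$ holds by \eqref{e:rows}. Since $d_0$ does not depend on $d$, finitely many applications of Proposition \ref{p:boot} give $\mathbf P(1)$. A block of order $N$ has $O(2^N)$ columns, so every block of large order satisfies
\[
\|T\|\le2^{-\epsilon N}+C2^{-N/2}.
\]
This contradicts the definition of $\eta$. Hence $\eta\le0$, and Theorem \ref{t:sieve} is proved.\qed

\section{Proof of Theorem \ref{t:main}}\label{s:final}

Fix $\gamma>\gamma_*$ and write $s_i=s_i(\gamma)$. Put $\varphi=\psi-\gamma-s_1J$ and $s=s_1-s_2\ge0$. Since $s_1+s_2<0$, we have $s_1<s/2$.

The variational principle gives $\Pr(\varphi)=0$. The function $\varphi+sJ=\psi-\gamma-s_2J$ has nonpositive sums over periodic orbits, and every word can be closed up with $O(1)$ letters. So \eqref{e:gibbs} holds.

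\subsection{A norm adapted to the frequency}

Let $\mathcal W_l$ be the set of words $w$ with $r_w\le2^{-l}$ such that no proper suffix has this property. The intervals $I_w$, $w\in\mathcal W_l$, cover $K$, have length $\asymp2^{-l}$, and are at mutual distance at least $c2^{-l}$. They are nested as $l$ increases.

Choose $n$ with $4^{n-1}<\nu\le4^n$, and put $\lambda=2^{-n}\nu$. For $f\in C^1(I)$ define
\[
\mathcal N(f)^2=\sum_{w\in\mathcal W_{2n}}m(I_w)\|f\circ\phi_w\|_{C^1}^2 .
\]

Let $|z|\ge e^\gamma$ and $g=f-z^{-1}\M_\nu f$. Let $Y$ be a set of words of length $O(n)$ whose cylinders partition the infinite words starting at $i$. Iterating the equation gives, on $I_i$,
\begin{equation}\label{e:iterate}
f=f_Y+g_Y,\qquad f_Y=\sum_{y\in Y}z^{-|y|}e^{S_y(\psi+i\nu\tau)}f\circ\phi_y,\qquad\|g_Y\|_{C^1}\le\nu^C\|g\|_{C^1}.
\end{equation}

\subsection{Contraction}

Fix $P\in\mathcal W_n$, with last letter $i$, and $p\in K\cap I_P$. Take $Y=Y(C_12^n,p)$, with the constant $C_1$ so large that $r_y\le2^{-n}$ on $Y$. On $I_P$ use the coordinate $t=2^n(x-p)$. There
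\[
\nu S_y\tau(x)-\nu S_y\tau(p)-\lambda\zeta_y(p)t
\]
is bounded in $C^1$ as a function of $t$. Also $e^{S_y(\psi-\gamma)}\asymp2^{ns_1}\mu_i[y]$. Hence
\begin{equation}\label{e:local}
f_Y=2^{ns_1}\sum_{y\in Y}\mu_i[y]\,b_y(t)\,e^{i\lambda\zeta_y(p)t},\qquad\|b_y\|_{C^1}\le C\|f\circ\phi_{Py}\|_{C^1}.
\end{equation}

For each $w\in\mathcal W_{2n}$ with $I_w\subset I_P$, choose any point of $I_w$, with coordinate $t_w$. These points are the leaves of an $s$-tree of depth $n$, with a uniform constant $C_0$. Its nodes of level $l$ are the $w\in\mathcal W_{n+l}$ with $I_w\subset I_P$, with masses $m_w=m(I_w)/m(I_P)$. The transpose of Theorem \ref{t:sieve}, in the discrete form \eqref{e:discrete}, gives for constant $b_y$
\begin{equation}\label{e:dual}
\sum_wm_w\Bigl|\sum_y\mu_i[y]\,b_y(t_w)\,e^{i\lambda\zeta_y(p)t_w}\Bigr|^2\le C2^{-(s-\epsilon)n}\sum_y\mu_i[y]\,\|b_y\|_{C^1}^2 .
\end{equation}
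For general $b_y$, write $b_y(t_w)=b_y(t_-)+\int b_y'(t)1_{t\le t_w}dt$, where $t_-$ is the left endpoint. Minkowski's inequality then gives \eqref{e:dual} as well.

The derivative of $f_Y\circ\phi_w$ is bounded by $C2^{-n}|\partial_tf_Y|$. Differentiating the exponentials in \eqref{e:local} gives a sum of the same form, with amplitudes $i2^{-n}\lambda\zeta_y(p)b_y$. Differentiating the amplitudes gives at most $2^{ns_1-n}(\sum_y\mu_i[y]\|b_y\|^2_{C^1})^{1/2}$, and $2^{-n}\le2^{-sn/2}$. Since the points $t_w$ are arbitrary,
\[
\sum_{I_w\subset I_P}m(I_w)\|f_Y\circ\phi_w\|_{C^1}^2\le C2^{(2s_1-s+\epsilon)n}\sum_{y\in Y}m(I_{Py})\|f\circ\phi_{Py}\|_{C^1}^2 .
\]

We have $c4^{-n}\le r_{Py}\le4^{-n}$. So deleting $O(1)$ letters from $Py$ leaves a suffix $w'\in\mathcal W_{2n}$. The map $(P,y)\mapsto w'$ is $O(1)$-to-one, $m(I_{Py})\le m(I_{w'})$, and $\|f\circ\phi_{Py}\|_{C^1}\le\|f\circ\phi_{w'}\|_{C^1}$. Summing over $P$ gives
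\[
\mathcal N(f)\le C2^{(s_1-s/2+\epsilon/2)n}\mathcal N(f)+\nu^C\|g\|_{C^1}.
\]
Choose $\epsilon<s-2s_1$. For large $\nu$ we get $\mathcal N(f)\le2\nu^C\|g\|_{C^1}$.

Finally, apply \eqref{e:iterate} on each $I_i$ with $Y=Y(C_14^n,p)$, $p\in K\cap I_i$. Since $m(I_w)\ge\nu^{-C}$ on $\mathcal W_{2n}$, this gives $\|f\|_{C^1}\le\nu^C(\mathcal N(f)+\|g\|_{C^1})$. Hence, with a larger $C$,
\[
\|f\|_{C^1}\le\nu^C\|(z-\M_\nu)f\|_{C^1}\qquad\text{for all }|z|\ge e^\gamma .
\]
A spectral value of maximal modulus is an approximate eigenvalue. So $\M_\nu$ has no spectrum in $|z|\ge e^\gamma$, and the resolvent bound follows. The statement about $\gam{conj}$ follows from Proposition \ref{p:compare}.\qed

\appendix

\section{Examples}\label{s:examples}

\begin{lem}\label{l:sep}
Let $k=1$, or let $k=2$ and the maps be affine. Suppose that $(S_ag)^{(k)}(p)\ne(S_bg)^{(k)}(p)$ whenever $p\in K\cap I_i$ and $a,b$ are infinite words starting at $i$ with $a_1\ne b_1$. Then $g$ is partially captive of order $k$.
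\end{lem}

\begin{proof}
By compactness the difference is at least some $c>0$. By \eqref{e:chain}, infinite extensions of distinct words of $Y(\lambda,p)$ then give values at distance at least $c'|\lambda|^{-k}$. Passing from a word of $Y(\lambda,p)$ to an extension changes the value by $O(|\lambda|^{-k})$. So the count in the definition is bounded.
\end{proof}

For $k=1$, the hypothesis says that the symbolic coding of the trapped set in phase space, for the roof function $g$, is injective. This follows from minimal captivity \cite[Section 4.3]{FW}. The hypothesis is stable under small smooth perturbations of $g$ and of the maps, the maps remaining affine if $k=2$.

\subsection{Linear IFS with a quadratic roof function}

Take the two-branch linear model of \cite[Appendix A]{FW}, with slopes $\lambda_1+\lambda_2<1$. Let $\tau''$ be equal to a constant $t_j$ on $I_j$. The values $(S_a\tau)''$ form the attractor of the two maps $u\mapsto\lambda_j^2(u+t_j)$. Its two halves are disjoint as soon as the fixed points differ, that is,
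\[
\frac{t_1\lambda_1^2}{1-\lambda_1^2}\ne\frac{t_2\lambda_2^2}{1-\lambda_2^2}.
\]
Then (A) holds for $\tau$ and for all smooth roof functions $C^2$-close to it.

For instance, take $\lambda_1=\lambda_2=\frac13$, with $\tau=0$ on $I_1$ and $\tau(x)=x^2$ on $I_2$. For every constant potential, including $V=0$, $V=J/2$ and $V=J$,
\[
\gam{asympt}\le\gam{conj}=V-\log3+\tfrac12\log2 .
\]
The piecewise linear roof function used in \cite{FW} does not satisfy Assumption \ref{a}.

\subsection{Truncated Gauss map}

For the branches $x\mapsto1/(x+j)$, $1\le j\le N_0$, with $N_0\ge2$, the roof function $-J$ is minimally captive \cite[Proposition 7.1]{AFW}. So (N) holds for this map with any minimally captive $\tau$, and for all nearby smooth systems.

Now take $\tau=-J$ and $V=(1-b)J$ with $b\in\R$, for this map or any other with $J$ partially captive of order $1$. Then
\[
\M_\nu f=\sum_j|\phi_{ij}'|^{b+i\nu}f\circ\phi_{ij},\qquad s_1(0)+s_2(0)=\delta-2b .
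\]
So for every $b>\delta/2$, the spectral radius is less than $1$ at all large frequencies. This is the threshold predicted in \cite{JN} for Schottky groups.

\section{Comparison of the bounds}\label{s:compare}

We prove Proposition \ref{p:compare}. For an invariant measure $\mu$ write $h$, $\bar\psi$, $\chi$ for $h_\mu$, $\int\psi\,d\mu$, $\int J\,d\mu$. Since $h\le\delta\chi$, we have $s_1\le s_2+\delta$. Moreover $s_2<s_1$. Otherwise a measure attaining $s_2$ would be an equilibrium state of $\psi-\gamma-s_1J$ with zero entropy, whereas the unique equilibrium state has positive entropy.

At $\gam{Gibbs}$ we have $s_1=0$, so $s_1+s_2<0$. At $\gam{sc}$ we have $s_2\le-\frac12$, so $s_1+s_2\le\delta-1<0$.

For $\gam{up}$, add a constant to $V$ so that $\Pr(2\psi)=0$. This shifts all the bounds equally. Convexity gives
\[
2\Pr(\psi)\le\Pr(2\psi+\delta J)+\Pr(-\delta J),
\]
so $\beta\le\delta<1$. Thus $t=1/(2\beta)$ lies in $(\frac12,1]$, and $\gam{up}=t\Pr(\psi)$. By the variational principle,
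\[
h+\bar\psi\le\min\bigl(\Pr(\psi),\tfrac12\delta\chi\bigr),\qquad\bar\psi\le\min\bigl(\Pr(\psi)-\tfrac12\beta\chi,\,0\bigr).
\]
In each inequality, average the two bounds with weights $t$ and $1-t$. At $\gam{up}$ this gives $s_1\le\frac12(1-t)\delta<\frac14$ and $s_2\le-\frac14$. Hence $\gamma_*<\gam{up}$.

Finally, if $\psi=c-\frac\delta2J$ with $c$ constant, then $\gam{conj}=c$, $s_1(c)=\frac\delta2$ and $s_2(c)=-\frac\delta2$. So $\gamma_*=\gam{conj}$.\qed

\begin{thebibliography}{AFW}
\small
\bibitem[AFW]{AFW} J.-F. Arnoldi, F. Faure, T. Weich. Asymptotic spectral gap and Weyl law for Ruelle resonances of open partially expanding maps. \emph{Ergodic Theory Dynam. Systems} 37, 2017.
\bibitem[BD1]{BD1} J. Bourgain, S. Dyatlov. Fourier dimension and spectral gaps for hyperbolic surfaces. \emph{Geom. Funct. Anal.} 27, 2017.
\bibitem[BD2]{BD2} J. Bourgain, S. Dyatlov. Spectral gaps without the pressure condition. \emph{Ann. of Math.} 187, 2018.
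\bibitem[Bo]{Bo} R. Bowen. \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}. Lecture Notes in Math. 470, 1975.
\bibitem[CD]{CD} A. Cohen, S. Dyatlov. A $1/40$ spectral gap for surfaces with $\delta=1/2$. arXiv:2609.30261.
\bibitem[CDY]{CDY} E. Cand\`es, L. Demanet, L. Ying. A fast butterfly algorithm for the computation of Fourier integral operators. \emph{Multiscale Model. Simul.} 7, 2009.
\bibitem[Ch]{Ch} M. Christ. A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral. \emph{Colloq. Math.} 60/61, 1990.
\bibitem[DJ]{DJ} S. Dyatlov, L. Jin. Resonances for open quantum maps and a fractal uncertainty principle. \emph{Comm. Math. Phys.} 354, 2017.
\bibitem[Do]{Do} D. Dolgopyat. On mixing properties of compact group extensions of hyperbolic systems. \emph{Israel J. Math.} 130, 2002.
\bibitem[DP]{DP} D. Dolgopyat, M. Pollicott. Addendum to `Periodic orbits and dynamical spectra'. \emph{Ergodic Theory Dynam. Systems} 18, 1998.
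\bibitem[DZ]{DZ} S. Dyatlov, J. Zahl. Spectral gaps, additive energy, and a fractal uncertainty principle. \emph{Geom. Funct. Anal.} 26, 2016.
\bibitem[Fa]{Fa} F. Faure. Semiclassical origin of the spectral gap for transfer operators of a partially expanding map. \emph{Nonlinearity} 24, 2011.
\bibitem[FW]{FW} F. Faure, T. Weich. Global normal form and asymptotic spectral gap for open partially expanding maps. \emph{Comm. Math. Phys.} 356, 2017.
\bibitem[Ho]{Ho} M. Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.} 180, 2014.
\bibitem[JN]{JN} D. Jakobson, F. Naud. On the critical line of convex co-compact hyperbolic surfaces. \emph{Geom. Funct. Anal.} 22, 2012.
\bibitem[Kh]{Kh} O. Khalil. Exponential mixing via additive combinatorics. arXiv:2305.00527.
\bibitem[Na]{Na} F. Naud. Expanding maps on Cantor sets and analytic continuation of zeta functions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 38, 2005.
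\bibitem[Or]{Or} T. Orponen. On the projections of Ahlfors regular sets in the plane. Preprint, 2024.
\bibitem[RS]{RS} E. Rossi, P. Shmerkin. On measures that improve $L^q$ dimension under convolution. \emph{Rev. Mat. Iberoam.} 36, 2020.
\bibitem[Sh]{Sh} P. Shmerkin. On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions. \emph{Ann. of Math.} 189, 2019.
\bibitem[So]{So} L. Soares. Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay. arXiv:2610.17276.
\bibitem[Ta]{Ta} T. Tao. The logarithmically averaged Chowla and Elliott conjectures for two-point correlations. \emph{Forum Math. Pi} 4, 2016.
\bibitem[Ts1]{Ts1} M. Tsujii. Decay of correlations in suspension semi-flows of angle-multiplying maps. \emph{Ergodic Theory Dynam. Systems} 28, 2008.
\bibitem[Ts2]{Ts2} M. Tsujii. The error term of the prime orbit theorem for expanding semiflows. arXiv:1502.00422.
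\end{thebibliography}

\end{document}
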